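# Sharp convergence rates and boundary layers for periodic homogenization in Lipschitz domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider elliptic systems of order $2m$ with bounded measurable periodic coefficients in an arbitrary bounded Lipschitz domain. When the homogenized problem is symmetric, we prove the sharp $O(\varepsilon)$ convergence rate with no regularity assumption on the homogenized solution. This answers a question of Kenig, Lin and Shen. We then identify the term of order $\varepsilon$. This gives first-order expansions of solutions and eigenvalues, and homogenization of oscillating Dirichlet data, in Lipschitz domains. Finally, we show that without symmetry the rate can be worse than any prescribed power of $\varepsilon$, even in a square.

## 1. Introduction

### 1.1 Setting

Let $d\ge2$ and let $\Omega\subset\mathbb R^d$ be a bounded Lipschitz domain, with outer normal $\nu$ and surface measure $\sigma$. For an open set $O$ put $\delta_O(x)=\operatorname{dist}(x,\mathbb R^d\setminus O)$, and let $\delta=\delta_\Omega$. Throughout,
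$$p=\frac{2d}{d+1},\qquad q=p'=\frac{2d}{d-1}.$$

For an $\mathbb R^n$-valued function $u$, the array $\nabla^mu=(\partial^\alpha u)_{|\alpha|=m}$ takes values in a Euclidean space $\mathbb V$. Let $A:\mathbb T^d\to\operatorname{End}(\mathbb V)$ be measurable, with
$$A(y)\xi\cdot\xi\ge\mu|\xi|^2,\qquad |A(y)|\le\mu^{-1}.\tag{1.1}$$
For periodic $b$, write $b^\varepsilon(x)=b(x/\varepsilon)$ and let $\langle b\rangle$ be its mean.

For $\xi\in\mathbb V$, the corrector $\chi\xi\in H^m(\mathbb T^d;\mathbb R^n)$ is the mean-zero solution of $\langle A(\xi+\nabla^m\chi\xi)\cdot\nabla^m\zeta\rangle=0$ for all periodic $\zeta$. The homogenized tensor is $\bar A=\langle A(I+\nabla^m\chi)\rangle$. It is coercive, and $A^T$ homogenizes to $\bar A^T$. Let $L_\varepsilon$ and $L_0$ be the operators associated with
$$a_\varepsilon(u,v)=\int_\Omega A^\varepsilon\nabla^mu\cdot\nabla^mv,\qquad a_0(u,v)=\int_\Omega\bar A\nabla^mu\cdot\nabla^mv .$$

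For $0\le\varepsilon<1$, let $u_\varepsilon\in H^m(\Omega)$ solve one of the following problems.

**(D) Dirichlet, any $m\ge1$.** Here $L_\varepsilon u_\varepsilon=\sum_{|\alpha|<m}\partial^\alpha f_\alpha$ in $\Omega$, and $\partial^\alpha u_\varepsilon=g_\alpha$ on $\partial\Omega$ for $|\alpha|<m$. The array $(g_\alpha)$ belongs to $W\!A^{m,2}(\partial\Omega)$, the closure in $H^1(\partial\Omega)$ of the arrays of smooth functions. Put
$$\mathcal H=H_0^m(\Omega),\qquad \mathcal D=\sum_{|\alpha|<m}\big(\|f_\alpha\|_{L^p(\Omega)}+\|g_\alpha\|_{H^1(\partial\Omega)}\big).$$

**(N) Neumann, $m=1$.** Here $L_\varepsilon u_\varepsilon=f$, the conormal derivative of $u_\varepsilon$ is $g$, the data are compatible, and $\int_\Omega u_\varepsilon=0$. Put
$$\mathcal H=\Big\{v\in H^1(\Omega):\int_\Omega v=0\Big\},\qquad\mathcal D=\|f\|_{L^p(\Omega)}+\|g\|_{L^2(\partial\Omega)}.$$

Except in Theorem 5, we assume:

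**(S)** $L_0=L_0^*$ in case (D), and $\bar A=\bar A^T$ in case (N).

This holds whenever $A=A^T$. In case (D) it also holds for every scalar equation ($n=1$).

### 1.2 Previous results

**Convergence rates.** For $m=1$ and symmetric Hölder continuous $A$, Kenig, Lin and Shen [KLS] proved
$$\|u_\varepsilon-u_0\|_{L^2(\Omega)}\le C_s\,\varepsilon|\ln\varepsilon|^{\frac12+s}\big(\|f\|_{L^2(\Omega)}+\|g\|_{H^1(\partial\Omega)}\big),\qquad s>0.$$
They obtained the same rate for Neumann problems and for eigenvalues, and the rate $\varepsilon|\ln\varepsilon|$ in $H^{1/2}$ after subtracting a corrector. They noted that it is not known whether the logarithm is necessary, even for smooth domains.

For symmetric measurable coefficients, the rate $\varepsilon|\ln\varepsilon|$ was proved by Q. Xu [X] for $m=1$ and by Niu and Y. Xu [NX] for all $m$. The known $O(\varepsilon)$ estimates [Su, KLS, Sh, NSX] require additional regularity of $u_0$, typically $u_0\in H^{m+1}(\Omega)$. In Lipschitz domains this can fail even for smooth data.

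**Boundary layers.** The term of order $\varepsilon$ is governed by a problem with oscillating boundary data, raised in [BLP]. Moskow and Vogelius [MV] treated convex polygons with rational normals, where the limit depends on the subsequence. Gérard-Varet and Masmoudi [GM1, GM2] treated convex polygonal domains with Diophantine normals and smooth uniformly convex domains. Nearly optimal rates were then obtained in [AKMP, SZ], and Zhuge [Z1] treated smooth domains of finite type. Kim, Lee and Shahgholian [KLSh] gave a qualitative approach without curvature conditions, using the expansion of the Poisson kernel. Eigenvalue expansions appear in [MV, Pr, Z2]. For oscillating operators, these results need regular coefficients and a smooth or polygonal boundary.

### 1.3 New results

Fix an even $\varphi_0\in C_c^\infty(B(0,\frac12))$ with $\varphi_0\ge0$ and $\int\varphi_0=1$. Put $\varphi=1_{[-1/2,1/2]^d}*\varphi_0$, and let $S_\varepsilon$ be convolution with $\varepsilon^{-d}\varphi(\cdot/\varepsilon)$. This kernel is supported in $B(0,\ell)$, where $\ell:=d\varepsilon$. The operator $S_\varepsilon$ fixes affine functions, and
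$$S_\varepsilon b^\varepsilon=\langle b\rangle\qquad\text{for all }b\in L^1(\mathbb T^d).\tag{1.2}$$
Define
$$\Phi=S_\varepsilon\big(1_{\{\delta>2\ell\}}\nabla^mu_0\big),\qquad w_\varepsilon=u_\varepsilon-u_0-\varepsilon^m\chi^\varepsilon\Phi .$$

**Theorem 1 (sharp rate).** *In cases (D) and (N),*
$$\|u_\varepsilon-u_0\|_{W^{m-1,q}(\Omega)}+\|w_\varepsilon\|_{H^{m-1/2}(\Omega)}\le C\varepsilon\,\mathcal D,$$
*where $C$ depends only on $d,m,n,\mu$ and $\Omega$.*

Since $p<2<q$, the logarithms above are unnecessary. The order $\varepsilon$ is optimal, being the size of the corrector term in $H^{m-1}$.

Call a unit vector *irrational* if it does not belong to $\mathbb R\mathbb Z^d$. Call $\Omega$ *nonresonant* if $\nu(x)$ is irrational for $\sigma$-a.e. $x$. By Fubini's theorem, almost every rotation of any Lipschitz domain is nonresonant.

For $F\in C_c^\infty(\Omega)$, let $v_F\in\mathcal H$ solve $a_0(\phi,v_F)=\int_\Omega F\cdot\phi$ for all $\phi\in\mathcal H$.

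**Theorem 2 (first-order expansion).** *There are $c_1,\dots,c_d\in\operatorname{End}(\mathbb V)$ and a bounded Borel map $\Gamma:\mathbb S^{d-1}\times\mathbb T^d\to\operatorname{End}(\mathbb V)$, depending only on $A$ and the type of boundary condition, with the following properties. For irrational $\nu$, $\Gamma(\nu,\theta)$ is independent of $\theta$. Put*
$$\mathcal B_\varepsilon(u,v)=\lim_{t\to0}\int_{\{\delta>t\}}\sum_jc_j\,\partial_j\nabla^mu\cdot\nabla^mv+\int_{\partial\Omega}\Gamma\Big(\nu(x),\frac x\varepsilon\Big)\nabla^mu\cdot\nabla^mv\,d\sigma .$$
*Then $\int_\Omega u^1_\varepsilon\cdot F=-\mathcal B_\varepsilon(u_0,v_F)$ defines a function $u^1_\varepsilon$ with $\|u^1_\varepsilon\|_{H^{m-1/2}(\Omega)}\le C\mathcal D$, and*
$$\|u_\varepsilon-u_0-\varepsilon^m\chi^\varepsilon\Phi-\varepsilon u^1_\varepsilon\|_{H^s(\Omega)}=o(\varepsilon)\qquad\text{for all }s<m-\tfrac12 .$$
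*If $\Omega$ is nonresonant, then $\mathcal B_\varepsilon$ and $u^1_\varepsilon$ do not depend on $\varepsilon$.*

The existence of the limit and of the boundary values in $\mathcal B_\varepsilon$ is part of the proof. The coefficients are given by the cell formulas (3.7), (4.1) and (5.1).

**Corollary 3 (eigenvalues).** *Let $A=A^T$. Let $\lambda>0$ be an eigenvalue of the homogenized Dirichlet problem (any $m$), or of the homogenized Neumann or Steklov problem ($m=1$). Let $(\phi_i)$ be an orthonormal basis of its eigenspace. The eigenvalues of the oscillating problem that converge to $\lambda$ are*
$$\lambda+\varepsilon\beta_{\varepsilon,i}+o(\varepsilon),$$
*where the $\beta_{\varepsilon,i}$ are the eigenvalues of the symmetric part of $(\mathcal B_\varepsilon(\phi_i,\phi_j))_{i,j}$. These numbers are bounded, and they are independent of $\varepsilon$ if $\Omega$ is nonresonant.*

For $m=1$ and $\bar g\in L^2(\partial\Omega)$, we define the solution of $L_0\bar u=0$, $\bar u|_{\partial\Omega}=\bar g$ by transposition:
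$$\int_\Omega\bar u\cdot F=-\int_{\partial\Omega}\bar A(\bar g\otimes\nu)\cdot\nabla v_F\,d\sigma .\tag{1.3}$$

**Theorem 4 (oscillating Dirichlet data).** *Let $m=1$. There are uniformly bounded linear maps $\mathcal M(\nu,\theta):C^1(\mathbb T^d;\mathbb R^n)\to\mathbb R^n$, depending only on $A$ and independent of $\theta$ for irrational $\nu$, with the following property. Let $g\in C^1(\mathbb R^d\times\mathbb T^d;\mathbb R^n)$ and*
$$L_\varepsilon u^{\rm bl}_\varepsilon=0\ \text{ in }\Omega,\qquad u^{\rm bl}_\varepsilon=g(x,x/\varepsilon)\ \text{ on }\partial\Omega .$$
*Let $\bar u_\varepsilon$ solve (1.3) with $\bar g(x)=\mathcal M(\nu(x),x/\varepsilon)[g(x,\cdot)]$. Then $u_\varepsilon^{\rm bl}-\bar u_\varepsilon\to0$ in $H^s(\Omega)$ for all $s<\frac12$. In particular, $u^{\rm bl}_\varepsilon$ converges in $L^2(\Omega)$ in every nonresonant Lipschitz domain.*

Theorems 2 and 4 give no rate for their remainders. The works cited above do give rates in their more special geometries.

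**Theorem 5 (symmetry cannot be dropped).** *Let $d=n=2$, $m=1$ and $\Omega=(0,1)^2$. For every $s>0$ there are a real trigonometric polynomial $A$ satisfying (1.1) for some $\mu>0$, and $f\in C^\infty(\overline\Omega)$, such that the solutions with zero Dirichlet data satisfy*
$$\limsup_{\varepsilon\to0}\varepsilon^{-s}\|u_\varepsilon-u_0\|_{L^2(\Omega)}=\infty .$$

Theorem 1.4 of the preprint [NX] asserts every rate $\varepsilon^s$, $s<1$, without symmetry. Theorem 5 shows that this is false for systems. The step that fails is the regularity of $u_0$ claimed in Lemma 3.2 there. The uniform regularity theorems of [NX] need only some positive rate and are not contradicted.

### 1.4 Method

We begin with a duality argument in the spirit of [Su]. The logarithm comes from estimating an integral of $\nabla^{m+1}u_0$ against $\nabla^mv_F$ in absolute value. We replace its oscillating coefficient by its mean, and then use cancellation through a bilinear estimate of the type introduced by Dahlberg [Da].

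What remains at order $\varepsilon$ lives in a layer of width $O(\varepsilon)$. Meyers' estimate shows that this contribution is almost local at scale $\varepsilon$. The existence of tangent planes almost everywhere is then enough to compute it.

## 2. The homogenized problem

### 2.1 Quoted results

Let $k^*(z)=\sup\{|k(x)|:x\in\Omega,\ |x-z|<a\delta(x)\}$ be the nontangential maximal function. Different large apertures $a$ give equivalent $L^2(\partial\Omega)$ norms.

Under (S), the following hold for solutions $h\in H^m(\Omega)$ of $L_0h=0$ in any bounded Lipschitz domain.

**(F1)** $\|(\nabla^mh)^*\|_{L^2(\partial\Omega)}$ is at most a constant times the $W\!A^{m,2}$ norm of the Dirichlet data of $h$ ([PV, V]; see also [KiS, §1]). In case (N), it is at most a constant times the $L^2(\partial\Omega)$ norm of the conormal derivative (see [KS] and [KLS, §2]).

**(F2)** By [DKPV], applied to the first derivatives of $h$,
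$$\|(\nabla^mh)^*\|^2_{L^2(\partial\Omega)}\approx\int_\Omega\big(\delta|\nabla^{m+1}h|^2+|\nabla^mh|^2\big).$$

These results are sometimes stated for connected boundaries. The general case follows by applying them in boundary cylinders. We also use the adapted distance function of [Da, DKPV].

**(F3)** Above a Lipschitz graph there is a smooth function $\tau$ such that $\tau\approx\delta$, $|\nabla\tau|\approx1$, and $\delta|\nabla^2\tau|^2dx$ is a Carleson measure. In particular $\int\delta|\nabla^2\tau|^2|\psi|^2\le C\|\psi^*\|_{L^2}^2$.

### 2.2 A function space

Put $\tilde k(x)=\operatorname{avg}_{B(x,\delta(x)/2)}|k|$ and $Nk=(\tilde k)^*$. Let $Y$ be the closure of $C^\infty(\overline\Omega)$ in the norm
$$\|k\|_Y=\|k\|_{H^{1/2}(\Omega)}+\|Nk\|_{L^2(\partial\Omega)} .$$
For smooth $k$ we have $|k|\le Nk$ on $\partial\Omega$, so there is a bounded trace map $Y\to L^2(\partial\Omega)$. Boundary values of $m$-th derivatives are understood in this sense. By Sobolev's embedding, $Y\subset L^q(\Omega)$.

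**Lemma 2.1.**

(a) *Every $k\in Y$ can be written as $k_1+k_2$, with $k_1$ smooth in $\Omega$ and*
$$\|k_1^*\|_{L^2(\partial\Omega)}+\|\delta^{1/2}\nabla k_1\|_{L^2(\Omega)}+\|\delta^{-1/2}k_2\|_{L^2(\Omega)}\le C\|k\|_Y.$$
*Consequently,*
$$\int_{\Omega\cap\{\delta<t\}}|k|^2\le Ct\|k\|_Y^2\qquad(t>0).\tag{2.1}$$

(b) *$W^{1,p}(\Omega)\subset Y$ continuously.*

(c) *If $L_0h=0$ in $\Omega$ and $(\nabla^mh)^*\in L^2(\partial\Omega)$, then $\nabla^mh\in Y$, with norm at most $C\|(\nabla^mh)^*\|_{L^2}$. Its trace is its nontangential limit.*

(d) *Let $B\supset\overline\Omega$ be a fixed open ball. If $P\in C^\infty(\overline B)$ and $L_0P=0$ in $B\setminus\overline\Omega$, then $\|\nabla^mP\|_Y\le C\|P\|_{H^{m+1/2}(B)}$.*

*Proof.* For a ball or cube $Q$ of size $t$, with $k_Q=\operatorname{avg}_Qk$, we have
$$\int_Q|k-k_Q|^2\le Ct\iint_{Q\times Q}\frac{|k(x)-k(y)|^2}{|x-y|^{d+1}}\,dx\,dy.\tag{2.2}$$

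(a) Take a Whitney decomposition into cubes that are small compared with their distance to $\partial\Omega$, with a partition of unity $(\psi_Q)$. Put $k_1=\sum k_Q\psi_Q$. Then $|k_1|\le C\tilde k$. The other two bounds follow by summing (2.2) over enlarged Whitney cubes.

(b) For $k\in C_c^\infty(\mathbb R^d)$ we have $Nk\le C\,\mathsf Mk$ on $\partial\Omega$, where $\mathsf M$ is the Hardy–Littlewood maximal operator. The function $\mathsf Mk$ is continuous, and $\|\mathsf Mk\|_{W^{1,p}}\le C\|k\|_{W^{1,p}}$ by [Ki]. Now use the trace embedding $W^{1,p}(\Omega)\to L^2(\partial\Omega)$, the embedding $W^{1,p}\subset H^{1/2}$, and density.

(c) Put $k=\nabla^mh$. By (F2) and [JK, Theorem 4.1], $\|k\|_{H^{1/2}(\Omega)}\le C\|k^*\|_{L^2}$.

On a Lipschitz subdomain star-shaped about the origin, apply (F2) to $h-h(t\,\cdot)$. The right side tends to $0$ as $t\uparrow1$. Covering the boundary by such subdomains, we see that $k$ has nontangential limits a.e.

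Let $\zeta$ be a cutoff in a boundary chart with inward vertical direction $e$. The translates $(\zeta k)(\cdot+te)$ are smooth up to the boundary and converge to $\zeta k$ in $H^{1/2}$ as $t\downarrow 0$. At a.e. boundary point, $k$ is uniformly continuous on nontangential cones. Hence $N$ of the difference tends to $0$ a.e. It is dominated by a multiple of $k^*$ with a larger aperture, so it tends to $0$ in $L^2(\partial\Omega)$. A partition of unity proves (c).

(d) Put $k=\nabla^mP$ and $O=B\setminus\overline\Omega$. Interior estimates and (2.2) on Whitney cubes give $\int_O\delta_O|\nabla k|^2\le C\|k\|_{H^{1/2}(B)}^2$. By (F2) in the components of $O$, the exterior maximal function satisfies $\|k^*_{\rm ext}\|_{L^2(\partial\Omega)}\le C\|k\|_{H^{1/2}(B)}$.

Compare the average over a small ball in the interior cone at $z$ with the average over a ball of comparable size in the exterior cone. For a fixed large $i_0$, this gives
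$$Nk(z)^2\le Ck^*_{\rm ext}(z)^2+C\|k\|_{L^2(\Omega)}^2+C\sum_{i\ge i_0}2^{2id}\iint_{B(z,C2^{-i})^2}|k(x)-k(y)|^2\,dx\,dy.$$
Since $\sigma(\partial\Omega\cap B(x,t))\le Ct^{d-1}$, the integral of the last sum over $\partial\Omega$ is at most $C\|k\|^2_{H^{1/2}(B)}$. ∎

**Lemma 2.2.** *We have $u_0=P+h$, where $L_0h=0$ and*
$$\|P\|_{W^{m+1,p}(\Omega)}+\|\delta^{1/2}\nabla^{m+1}h\|_{L^2(\Omega)}+\|\nabla^mu_0\|_Y\le C\mathcal D .$$
*For $F\in C_c^\infty(\Omega)$ we have $\nabla^mv_F\in Y$ and $\|\nabla^mv_F\|_Y\le C\|F\|_{H^{1/2-m}(\mathbb R^d)}$.*

*Proof.* Extend the $f_\alpha$ (or $f$) by zero, and let $P$ be the convolution of the right-hand side with a fundamental solution of $L_0$. Calderón–Zygmund estimates give the bound for $P$. Its derivatives of order at most $m$ therefore have traces in $L^2(\partial\Omega)$. Apply (F1), (F2) and Lemma 2.1(c) to $h=u_0-P$, and Lemma 2.1(b) to $\nabla^mP$.

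The potential $P_F$ of $F$ is smooth, solves $L_0P_F=0$ outside $\Omega$, and satisfies $\|P_F\|_{H^{m+1/2}(B)}\le C\|F\|_{H^{1/2-m}}$. Lemma 2.1(d) bounds $\nabla^mP_F$ in $Y$, and hence in $L^2(\partial\Omega)$. Now apply the first part to $v_F-P_F$. In case (N) its right-hand side is the constant $-\operatorname{avg}_\Omega F$, which is also controlled by $\|F\|_{H^{-1/2}}$. ∎

For Lipschitz domains, $H^{m-1/2}(\Omega)$ is the dual of the closure of $C_c^\infty(\Omega)$ in $H^{1/2-m}(\mathbb R^d)$ [Mc, Chapter 3]. So these functions $F$ suffice to compute the $H^{m-1/2}(\Omega)$ norm.

### 2.3 The bilinear estimate

The next proof adapts the integration by parts of [Da, DKPV].

**Lemma 2.3.** *Let $h$ be a scalar component of a solution of $L_0u=0$ in $\Omega$, with $[h]:=\|\delta^{1/2}\nabla h\|_{L^2(\Omega)}<\infty$. For $k\in Y$,*
$$\sup_{t>0}\Big|\int_{\{\delta>t\}}\partial_jh\;k\Big|\le C[h]\,\|k\|_Y,$$
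*and these integrals converge as $t\to0$.*

*Proof.* Let $\mathcal Q$ be the determinant of the symbol of $L_0$. It is homogeneous and elliptic, of degree $M=2mn\ge2$, and $\mathcal Q(\partial)h=0$. By interior estimates,
$$G(x):=\sum_{l=1}^M\delta(x)^l\sup_{B(x,\delta(x)/2)}|\nabla^lh|\qquad\text{satisfies}\qquad\int_\Omega\frac{G^2}\delta\le C[h]^2.\tag{2.3}$$
We claim that, for Lipschitz $\psi$ with compact support in $\Omega$,
$$\Big|\int\partial_jh\,\psi\Big|\le C\Big(\int_{\operatorname{supp}\psi}\frac{G^2}\delta\Big)^{1/2}\Big(\|\psi^*\|_{L^2(\partial\Omega)}+\|\delta^{1/2}\nabla\psi\|_{L^2(\Omega)}\Big).\tag{2.4}$$

Since $\|\psi\|_{L^2(\Omega)}\le C\|\psi^*\|_{L^2}$, a partition of unity reduces the claim to $\psi$ supported in one boundary chart. Call a term *acceptable* if it is bounded by
$$C\int G\,\big(|\nabla\psi|+|\nabla^2\tau||\psi|\big).$$
By Cauchy–Schwarz and (F3), acceptable terms satisfy the bound in (2.4).

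A *term of order $l$* is an integral
$$\int\tau^{l-1}b(\nabla\tau)\,\partial^\alpha h\,\psi,\qquad|\alpha|=l,\quad b\in C^\infty(\mathbb R^d\setminus\{0\}).$$
The left side of (2.4) has order $1$. If $l<M$, write $\tau^{l-1}=l^{-1}|\nabla\tau|^{-2}\nabla\tau\cdot\nabla(\tau^l)$ and integrate by parts. This produces terms of order $l+1$ and acceptable terms. It remains to treat order $M$.

For $|\alpha|=M$ and $\eta\ne0$, the polynomial $\xi\mapsto\xi^\alpha-\eta^\alpha\mathcal Q(\xi)/\mathcal Q(\eta)$ vanishes on the line $\mathbb R\eta$. Integrate its gradient along the segment joining $\xi$ to its projection on that line. This writes it as
$$\sum_{i,i'}(\eta_{i'}\xi_i-\eta_i\xi_{i'})\,Q_{ii'}(\eta,\xi),$$
where $Q_{ii'}$ is smooth in $\eta\neq0$ and is a homogeneous polynomial of degree $M-1$ in $\xi$. Take $\eta=\nabla\tau(x)$ and use $\mathcal Q(\partial)h=0$. Then $\partial^\alpha h$ is a finite sum of expressions
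$$b(\nabla\tau)\,(\partial_{i'}\tau\,\partial_i-\partial_i\tau\,\partial_{i'})\,\partial^\beta h,\qquad|\beta|=M-1.$$
The vector fields here are divergence free and annihilate $\tau$. One more integration by parts therefore leaves only acceptable terms. This proves (2.4).

Now split $k=k_1+k_2$ as in Lemma 2.1(a). The integral against $k_2$ converges absolutely and has the required bound. Let $\eta_t=\min\{1,(\delta/t-1)_+\}$. For $\psi=\eta_tk_1$, the last factor in (2.4) is at most $C\|k\|_Y$, uniformly in $t$. So $\int\partial_jh\,\eta_tk_1$ has the required bound.

Applying (2.4) to $(\eta_t-\eta_{t'})k_1$ shows that these integrals are Cauchy as $t\to0$. Finally, replacing $\eta_t$ by $1_{\{\delta>t\}}$ changes the integral by at most
$$C\Big(\int_{\Omega\cap\{\delta<2t\}}G^2/\delta\Big)^{1/2}\|k_1^*\|_{L^2}.$$
This is at most $C[h]\|k\|_Y$ and tends to $0$. ∎

## 3. The sharp rate

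### 3.1 Two-scale remainders

Let $O$ be a bounded open set. Let $\mathcal G(O)$ be the closure in $L^2(O;\mathbb V)$ of the fields $\nabla^m\zeta$, where $\zeta\in C_c^\infty(O)$ in case (D) and $\zeta\in C_c^\infty(\mathbb R^d)$ in case (N). Thus $\mathcal G(\Omega)=\nabla^m\mathcal H$.

For arbitrary fields $U,V\in L^2(O;\mathbb V)$, not necessarily gradients, put
$$\Phi=S_\varepsilon(1_{\{\delta_O>2\ell\}}U),\qquad\Psi=S_\varepsilon(1_{\{\delta_O>4\ell\}}V).$$
A *remainder* is an expression
$$\mathcal R[U]=b_0^\varepsilon(U-\Phi)+\sum_{1\le|\alpha|\le m}\varepsilon^{|\alpha|}b_\alpha^\varepsilon\,\partial^\alpha\Phi,\qquad b_0\in L^\infty(\mathbb T^d),\quad b_\alpha\in L^2(\mathbb T^d),$$
or the same expression in $(V,\Psi)$. Putting the derivatives on the mollifier gives
$$\|\mathcal R[U]\|_{L^2(O\cap B(x,\ell))}\le C\|U\|_{L^2(O\cap B(x,2\ell))}\qquad(x\in\mathbb R^d).\tag{3.1}$$

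The remainder of a constant field vanishes on $\{\delta_O>5\ell\}$. So when $\delta_O(x)>6\ell$, we may subtract the local mean of $U$ on the right of (3.1). Take $O=\Omega$, square, and integrate in $x$. By (2.1) and (2.2),
$$\|\mathcal R[U]\|_{L^2(\Omega)}\le C\varepsilon^{1/2}\|U\|_Y.\tag{3.2}$$

We recall the standard flux corrector. Let $B=A(I+\nabla^m\chi)-\bar A$, with rows $B_\alpha$, $|\alpha|=m$. It has mean zero, and $\sum_\alpha\partial^\alpha B_\alpha=0$. Solve $\sum_{|\beta|=m}\partial^{2\beta}\Theta_\alpha=B_\alpha$ on $\mathbb T^d$ and put $\mathfrak B_{\beta\alpha}=\partial^\beta\Theta_\alpha-\partial^\alpha\Theta_\beta$. Then $\mathfrak B\in H^m(\mathbb T^d)$ is antisymmetric in $(\beta,\alpha)$, and $\sum_\beta\partial^\beta\mathfrak B_{\beta\alpha}=B_\alpha$.

By antisymmetry, the compactly supported field $J_\alpha=\sum_\beta\partial^\beta(\varepsilon^m\mathfrak B^\varepsilon_{\beta\alpha}\Phi)$ is orthogonal to $\mathcal G(O)$. Define
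$$R[U]=A^\varepsilon\big(U+\nabla^m(\varepsilon^m\chi^\varepsilon\Phi)\big)-\bar AU-J.$$
In the Leibniz expansion the terms $B^\varepsilon\Phi$ cancel, so $R[U]$ is a remainder:
$$R[U]=(A^\varepsilon-\bar A)(U-\Phi)+\sum_{1\le|\alpha|\le m}\varepsilon^{|\alpha|}Z_\alpha^\varepsilon\,\partial^\alpha\Phi,\qquad\|Z_\alpha\|_{L^2(\mathbb T^d)}\le C.\tag{3.3}$$

Let $\chi^*$ be the corrector of $A^T$, and put $\Pi=I+\nabla^m\chi^*$. By the Lax–Milgram lemma there is a unique field $W=\mathcal P^\varepsilon_OV$ such that
$$W-V\in\mathcal G(O),\qquad(A^\varepsilon)^TW-\bar A^TV\perp\mathcal G(O).\tag{3.4}$$

**Lemma 3.1.**

(a) *The field $E[V]:=\mathcal P^\varepsilon_\Omega V-\Pi^\varepsilon\Psi$ satisfies $\|E[V]\|_{L^2(\Omega)}\le C\varepsilon^{1/2}\|V\|_Y$. It equals $\mathcal P_\Omega^\varepsilon V$ on $\{\delta\le3\ell\}$.*

(b) *If $\partial O$ meets at most $K$ unit lattice cubes and $\eta\in\mathbb V$, then $\|\mathcal P^1_O\eta-\Pi\eta\|_{L^2(O)}^2\le CK|\eta|^2$.*

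*Proof.* Let $R^*[V]$ be the analogue of $R[U]$, built from $A^T$, $\chi^*$ and $\Psi$. The field
$$X=\mathcal P_O^\varepsilon V-V-\nabla^m(\varepsilon^m\chi^{*\varepsilon}\Psi)$$
belongs to $\mathcal G(O)$, and $(A^\varepsilon)^TX+R^*[V]\perp\mathcal G(O)$. Hence $\mu\|X\|_{L^2}\le\|R^*[V]\|_{L^2}$. Also, $\mathcal P_O^\varepsilon V-\Pi^\varepsilon\Psi-X$ is a remainder. So (3.2) gives the bound in (a), and $\Psi=0$ on $\{\delta\le3\ell\}$.

In (b), these remainders and $\Pi(\Psi-\eta)$ vanish on $\{\delta_O>5d\}$, and their $L^2$ norms on unit cubes are at most $C|\eta|$. ∎

From now on let $U=\nabla^mu_0$, unless stated otherwise. We have $w_\varepsilon\in\mathcal H$; in case (N) this uses $\int\chi^\varepsilon\Phi=0$, which follows from (1.2). Moreover,
$$A^\varepsilon\nabla^mw_\varepsilon+R[U]=A^\varepsilon\nabla^mu_\varepsilon-\bar A\nabla^mu_0-J\perp\mathcal G(\Omega).$$
Let $v\in\mathcal H$ with $V=\nabla^mv\in Y$. Then $\mathcal P^\varepsilon_\Omega V\in\mathcal G(\Omega)$, and (3.4) gives
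$$a_0(w_\varepsilon,v)=\int_\Omega A^\varepsilon\nabla^mw_\varepsilon\cdot\mathcal P^\varepsilon_\Omega V=-\int_\Omega R[U]\cdot\Pi^\varepsilon\Psi-\int_\Omega R[U]\cdot E[V].\tag{3.5}$$
By (3.2) and Lemma 3.1(a), for all $U,V\in Y$,
$$\Big|\int_\Omega R[U]\cdot E[V]\Big|\le C\varepsilon\|U\|_Y\|V\|_Y.\tag{3.6}$$

### 3.2 The interior term

With $e_j$ the $j$-th unit multi-index, put
$$c_j=\langle\Pi^TZ_{e_j}\rangle,\qquad c\nabla U=\sum_jc_j\partial_jU .\tag{3.7}$$

**Lemma 3.2.** *For $U=\nabla^mu_0$ and $V\in Y$, the quantity $\varepsilon^{-1}\int_\Omega R[U]\cdot\Pi^\varepsilon\Psi$ is bounded in absolute value by $C\mathcal D\|V\|_Y$. As $\varepsilon\to0$, it converges to $\lim_{t\to0}\int_{\{\delta>t\}}c\nabla U\cdot V$.*

*Proof.* Since $\varphi$ is even, the quantity equals
$$\int_{\{\delta>4\ell\}}\mathcal T_\varepsilon U\cdot V,\qquad\text{where }\ \mathcal T_\varepsilon U=\varepsilon^{-1}S_\varepsilon\big((\Pi^\varepsilon)^TR[U]\big).$$

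Let $\delta(x)>4\ell$ and $B_x=B(x,2\ell)$. For any field $U$ we have $\Phi=S_\varepsilon U$ on $B(x,\ell)$, and (3.1) gives
$$|\mathcal T_\varepsilon U(x)|\le C\varepsilon^{-1}\big(\operatorname{avg}_{B_x}|U|^2\big)^{1/2}.$$
If $U$ is affine, then $R[U]=\varepsilon\sum_jZ^\varepsilon_{e_j}\partial_jU$ on $B(x,\ell)$. In that case (1.2) gives exactly $\mathcal T_\varepsilon U(x)=c\nabla U$.

Subtract from $U$ its mean over $B_x$ and use the Sobolev–Poincaré inequality. Alternatively, subtract its first-order Taylor polynomial at $x$. These give, respectively,
$$|\mathcal T_\varepsilon U(x)|\le C\big(\operatorname{avg}_{B_x}|\nabla U|^p\big)^{1/p},\qquad|\mathcal T_\varepsilon U(x)-c\nabla U(x)|\le C\varepsilon\sup_{B_x}|\nabla^2U|.\tag{3.8}$$

Write $\nabla^mu_0=U_1+U_2$, where $U_1=\nabla^mP$ and $U_2=\nabla^mh$ as in Lemma 2.2.

By the first inequality in (3.8), the operators $1_{\{\delta>4\ell\}}\mathcal T_\varepsilon:W^{1,p}\to L^p$ are uniformly bounded. By the second inequality and density, they converge strongly to $c\nabla$. Since $V\in L^q=L^{p'}$, this proves the lemma for $U_1$.

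For $U_2$, let $G$ be the sum of the functions (2.3) over its components. Since $B_x\subset B(x,\delta(x)/2)$, we have $|\mathcal T_\varepsilon U_2-c\nabla U_2|\le C\varepsilon G/\delta^2$. Hence
$$\int_{\{\delta>4\ell\}}|\mathcal T_\varepsilon U_2-c\nabla U_2||V|\le C\Big(\int_{\{\delta>\varepsilon\}}\frac\varepsilon\delta\,\frac{G^2}\delta\Big)^{1/2}\Big(\varepsilon\int_{\{\delta>\varepsilon\}}\frac{|V|^2}{\delta^2}\Big)^{1/2}.$$
The last factor is at most $C\|V\|_Y$, by (2.1) on dyadic layers. The first factor is at most $C\mathcal D$, and it tends to $0$ by dominated convergence. Lemma 2.3 handles the remaining integral $\int_{\{\delta>4\ell\}}c\nabla U_2\cdot V$. ∎

**Proof of Theorem 1.** By (3.5), (3.6) and Lemmas 2.2 and 3.2,
$$|a_0(w_\varepsilon,v)|\le C\varepsilon\mathcal D\|\nabla^mv\|_Y\qquad(v\in\mathcal H,\ \nabla^mv\in Y).\tag{3.9}$$
Taking $v=v_F$ gives $|\int F\cdot w_\varepsilon|\le C\varepsilon\mathcal D\|F\|_{H^{1/2-m}}$. Thus $\|w_\varepsilon\|_{H^{m-1/2}}\le C\varepsilon\mathcal D$. Sobolev's embedding gives the same bound in $W^{m-1,q}$.

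For $i<m$ we have $\nabla^i\chi\in H^1(\mathbb T^d)\subset L^q(\mathbb T^d)$. As in (3.1), this gives
$$\|(\nabla^i\chi)^\varepsilon\nabla^j\Phi\|_{L^q}\le C\varepsilon^{-j}\|U\|_{L^q}.$$
By the Leibniz rule, $\|\varepsilon^m\chi^\varepsilon\Phi\|_{W^{m-1,q}}\le C\varepsilon\mathcal D$. ∎

## 4. The boundary layer

For an open set $D\subset\mathbb R^d$ put $\rho_D=\varphi*1_{\{\delta_D>2d\}}$. Given $b_\alpha\in L^2(\mathbb T^d;\mathbb V)$ for $|\alpha|\le m$, define the *layer profile*
$$r_D=1_D\sum_{|\alpha|\le m}b_\alpha\,\partial^\alpha(1-\rho_D).$$
It vanishes outside $\Sigma_D=\{0<\delta_D\le3d\}$.

Let $\omega$ be the volume of the unit ball of $\mathbb R^{d-1}$. For $z\in\partial D$ and $T\ge10d$, define $\gamma_T(D,z)\in\mathbb V$ by
$$\gamma_T(D,z)\cdot\eta=\frac1{\omega T^{d-1}}\int_{D\cap B(z,T)}r_D\cdot\mathcal P^1_{D\cap B(z,2T)}\eta\qquad(\eta\in\mathbb V).\tag{4.1}$$
For the half-space $H_{\nu,\theta}=\{y:(y-\theta)\cdot\nu<0\}$, write $\gamma_T(\nu,\theta)=\gamma_T(H_{\nu,\theta},\theta)$. This function is periodic in $\theta$.

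**Proposition 4.1.** *For every $\nu$, the limit $\gamma(\nu,\theta)=\lim_{T\to\infty}\gamma_T(\nu,\theta)$ exists, uniformly in $\theta$. It is Borel, linear in $(b_\alpha)$, and bounded by $C\sum\|b_\alpha\|_{L^2}$. It is independent of $\theta$ when $\nu$ is irrational. For all $a\in C(\overline\Omega)$ and $V\in Y$, as $\varepsilon\to0$,*
$$\frac1\varepsilon\int_\Omega a(x)\,r_{\Omega/\varepsilon}\Big(\frac x\varepsilon\Big)\cdot\mathcal P^\varepsilon_\Omega V\,dx-\int_{\partial\Omega}a\,\gamma\Big(\nu(x),\frac x\varepsilon\Big)\cdot V\,d\sigma\longrightarrow0.\tag{4.2}$$

*Proof.* Normalize so that $\sum\|b_\alpha\|_{L^2}\le1$. Below, $D$ is either a half-space or $\Omega/\varepsilon$ with $\varepsilon T$ small, and $O=D\cap B(z,2T)$. Both $\partial O$ and $\Sigma_D\cap O$ meet at most $CT^{d-1}$ unit lattice cubes. By periodicity and Lemma 3.1(b),
$$\|r_D\|^2_{L^2(O)}+\|\Pi\|^2_{L^2(\Sigma_D\cap O)}\le CT^{d-1},\qquad\|\mathcal P_O^1\eta-\Pi\eta\|_{L^2(O)}^2\le CT^{d-1}|\eta|^2.\tag{4.3}$$
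In particular $|\gamma_T(D,z)|\le C$.

**Step 1: localization.** Let $D'$ be a bounded open set with $D'\cap B(z,2T)=O$. Let $V'$ be a bounded field on $D'$, and put
$$W=\mathcal P^1_{D'}V',\qquad\mathcal E(z)^2=T^{1-d}\int_O|W-\Pi V'|^2.$$
We claim that, for all $\eta\in\mathbb V$,
$$\Big|\frac1{\omega T^{d-1}}\int_{D\cap B(z,T)}r_D\cdot W-\gamma_T(D,z)\cdot\eta\Big|\le CT^{-\kappa}\big(\mathcal E(z)+|\eta|\big)+C_T\|V'-\eta\|_{L^\infty(O)},\tag{4.4}$$
where $\kappa>0$ and $C$ do not depend on $T$ or $\varepsilon$.

Put $X=W-\mathcal P_O^1\eta$. By (4.3),
$$\|X\|_{L^2(O)}\le CT^{\frac{d-1}2}\big(\mathcal E(z)+|\eta|\big)+C_T\|V'-\eta\|_{L^\infty(O)}.$$
By (3.4), $X-(V'-\eta)=\nabla^m\psi$, where $\psi$ solves the system with coefficients $A^T$ and divergence-form data $(\bar A^T-A^T)(V'-\eta)$. On $\partial D\cap B(z,2T)$ it satisfies the zero Dirichlet condition in case (D), and the natural boundary condition in case (N).

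Meyers' estimate gives an exponent $s>2$ such that
$$\Big(T^{-d}\int_{D\cap B(z,T)}|X|^s\Big)^{1/s}\le C\Big(T^{-d}\int_O|X|^2\Big)^{1/2}+C\|V'-\eta\|_{L^\infty(O)}.$$
This is the usual consequence of the Caccioppoli and Sobolev–Poincaré inequalities and Gehring's lemma. The constants $s$ and $C$ depend only on $d,m,n,\mu$ and the Lipschitz constant.

The set $\Sigma_D\cap B(z,T)$ has measure at most $CT^{d-1}$. With $\kappa=\frac12-\frac1s$, Hölder's inequality therefore gives
$$\|X\|_{L^2(\Sigma_D\cap B(z,T))}\le CT^{-\kappa}\|X\|_{L^2(O)}+C_T\|V'-\eta\|_{L^\infty(O)}.$$
Now (4.4) follows from Cauchy–Schwarz and (4.3).

**Step 2: continuity for fixed $T$.** Let $H=H_{\nu,\theta}$, and let $z_j\in\partial D_j$ converge to $\theta$. Suppose that each compact subset of $H$ eventually lies in $D_j$, and that each compact subset of $\mathbb R^d\setminus\overline H$ eventually misses $D_j$. We claim that
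$$\gamma_T(D_j,z_j)\to\gamma_T(\nu,\theta).$$

We have $\delta_{D_j}\to\delta_H$ locally uniformly. Hence $\rho_{D_j}\to\rho_H$ in $C^\infty_{\rm loc}$, and $1_{B(z_j,T)}r_{D_j}\to1_{B(\theta,T)}r_H$ in $L^2$.

Put $O_j=D_j\cap B(z_j,2T)$, and let $O$ be the half-ball $H\cap B(\theta,2T)$. The fields $1_{O_j}\mathcal P^1_{O_j}\eta$ are bounded in $L^2$. Let $W$ be a weak limit point. It vanishes outside $O$, and $W-\eta\in\mathcal G(O)$ for the following reasons.

- In case (D), the potentials in $H_0^m(O_j)$ converge weakly along a subsequence to a function in $H^m(\mathbb R^d)$ supported in $\overline O$. Such a function lies in $H^m_0(O)$.
- In case (N), $W-\eta$ is curl free in the half-ball $O$.

The orthogonality in (3.4) passes to the limit for each smooth test function. Thus $W=\mathcal P_O^1\eta$, which proves the claim.

In particular, $\gamma_T$ is continuous on $\mathbb S^{d-1}\times\mathbb T^d$. Moreover, at every point $x$ where $\partial\Omega$ is differentiable,
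$$\gamma_T(\Omega/\varepsilon,x/\varepsilon)-\gamma_T(\nu(x),x/\varepsilon)\to0\qquad(\varepsilon\to0).\tag{4.5}$$
To see this, pass from any sequence $\varepsilon\to0$ to a subsequence along which $x/\varepsilon$ converges modulo $\mathbb Z^d$. Then translate by lattice vectors and apply the claim.

**Step 3: the limit $T\to\infty$.** Let $H=H_{\nu,\theta}$, $|\eta|=1$ and $T'\ge4T$. Apply (4.4) with $D=H$, $D'=H\cap B(\theta,2T')$ and $V'=\eta$. Average over $z\in\Delta=\partial H\cap B(\theta,T')$.

By Fubini's theorem and (4.3) at scale $T'$, we have $\operatorname{avg}_\Delta\mathcal E^2\le C$. The average of the first term in (4.4) is
$$\frac1{\omega T'^{\,d-1}}\int_{D'}\vartheta\,r_H\cdot W,\qquad\vartheta(y)=\frac{\sigma(\Delta\cap B(y,T))}{\omega T^{d-1}}.$$
Here $0\le\vartheta\le1$. Also, $\vartheta=1+O(1/T)$ on $\Sigma_H\cap B(\theta,T'-T)$, and $\vartheta=0$ outside $B(\theta,T'+T)$. The part of $\Sigma_H$ between these two spheres meets at most $CT\,T'^{\,d-2}$ unit cubes. By (4.3), $\|W\|^2_{L^2(\Sigma_H\cap D')}\le CT'^{\,d-1}$. Cauchy–Schwarz now gives
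$$\Big|\gamma_{T'}(\nu,\theta)-\operatorname*{avg}_{y\in\nu^\perp,\ |y|<T'}\gamma_T(\nu,\theta+y)\Big|\le CT^{-\kappa}+C(T/T')^{1/2}.\tag{4.6}$$

Fix $\nu$ and $T$. As $T'\to\infty$, the averages in (4.6) converge uniformly in $\theta$, and their limit has Fourier modes only in $\mathbb Z^d\cap\mathbb R\nu$. This is immediate for exponentials, and it extends to the continuous function $\gamma_T(\nu,\cdot)$ by uniform approximation.

Since $T$ is arbitrary, (4.6) shows that $\gamma_{T'}(\nu,\cdot)$ is uniformly Cauchy. For irrational $\nu$, its limit is a uniform limit of constants. This proves all the assertions except (4.2).

**Step 4: proof of (4.2).** We have $\|r_{\Omega/\varepsilon}(\cdot/\varepsilon)\|_{L^2(\Omega)}\le C\varepsilon^{1/2}$. By Lemma 3.1(a), both terms in (4.2) are bounded by $C\|a\|_\infty\|V\|_Y$. So we may assume $V\in C^\infty(\overline\Omega)$, and we let constants depend on $a$ and $V$.

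Put $D=D'=\Omega/\varepsilon$, $V'(y)=V(\varepsilon y)$, and
$$W=\mathcal P^1_DV'=(\mathcal P^\varepsilon_\Omega V)(\varepsilon\,\cdot).$$
For smooth $V$ we have $\|\Pi^\varepsilon(\Psi-V)\|_{L^2(\Omega)}\le C\varepsilon^{1/2}$. Lemma 3.1(a) therefore gives
$$\varepsilon^{d-1}\Big(\int_D|W-\Pi V'|^2+\int_{\Sigma_D}|W|^2\Big)\le C.\tag{4.7}$$
By Fubini's theorem, $\varepsilon^{d-1}\int_{\partial D}\mathcal E^2\,d\sigma\le C$.

Apply (4.4) with $\eta=V'(z)$, multiply by $\varepsilon^{d-1}a(\varepsilon z)$, and integrate over $z\in\partial D$. Use (4.5), dominated convergence and the uniform continuity of $a$. For fixed $T$, as $\varepsilon\to0$,
$$\varepsilon^{d-1}\int_D\vartheta_\varepsilon\,a(\varepsilon y)\,r_D\cdot W\,dy=\int_{\partial\Omega}a\,\gamma_T\Big(\nu(x),\frac x\varepsilon\Big)\cdot V\,d\sigma+O(T^{-\kappa})+o(1),\tag{4.8}$$
where $\vartheta_\varepsilon(y)=\sigma(\partial D\cap B(y,T))/(\omega T^{d-1})\le C$.

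At a.e. $x\in\partial\Omega$ we have $\sigma(\partial\Omega\cap B(x,t))/(\omega t^{d-1})\to1$ as $t\to0$. Comparing with the balls $B(x/\varepsilon,T\pm4d)$, we find that at such points
$$\limsup_{\varepsilon\to0}\ \sup_{B(x/\varepsilon,4d)}|\vartheta_\varepsilon-1|\le C/T.$$
Every $y\in\Sigma_D$ satisfies $\sigma(\partial D\cap B(y,4d))\ge c>0$. Consequently,
$$\varepsilon^{d-1}\int_D|\vartheta_\varepsilon-1|^2|r_D|^2\le C\int_{\partial\Omega}\sup_{B(x/\varepsilon,4d)}|\vartheta_\varepsilon-1|^2\,d\sigma(x)\le CT^{-2}+o(1).$$
By (4.7), we may therefore replace $\vartheta_\varepsilon$ by $1$ in (4.8). The left side then becomes the first term of (4.2). The upper limit of the absolute value of (4.2) is thus at most
$$CT^{-\kappa}+C\int_{\partial\Omega}\sup_\theta|\gamma_T(\nu(x),\theta)-\gamma(\nu(x),\theta)|\,d\sigma(x).$$
This tends to $0$ as $T\to\infty$, by Step 3 and dominated convergence. ∎

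## 5. First-order asymptotics

**Proof of Theorem 2.** For $\xi\in\mathbb V$, let $\Gamma(\nu,\theta)\xi$ be the vector $\gamma(\nu,\theta)$ associated with the layer profile
$$r_D^\xi=1_D\Big[(1-\rho_D)(A-\bar A)\xi+\sum_{1\le|\alpha|\le m}(\partial^\alpha\rho_D)\,Z_\alpha\xi\Big].\tag{5.1}$$
We claim that, for all $U,V\in Y$,
$$\frac1\varepsilon\int_\Omega R[U]\cdot E[V]-\int_{\partial\Omega}\Gamma\Big(\nu(x),\frac x\varepsilon\Big)U\cdot V\,d\sigma\to0.\tag{5.2}$$

By (3.6), we may take $U\in C^\infty(\overline\Omega)$. Then, for $|\alpha|\le m$ and uniformly in $\Omega$,
$$\varepsilon^{|\alpha|}\partial^\alpha\Phi(x)=(\partial^\alpha\rho_{\Omega/\varepsilon})(x/\varepsilon)\,U(x)+O(\varepsilon).$$
Write $U=\sum_iU^i\xi_i$ in a basis of $\mathbb V$. By (3.3), $R[U]$ differs from $\sum_iU^i(x)\,r^{\xi_i}_{\Omega/\varepsilon}(x/\varepsilon)$ by $O(\varepsilon)$ in $L^2(\Omega)$. This difference contributes $O(\varepsilon^{1/2})$ to (5.2). On the support of the profiles, $E[V]=\mathcal P^\varepsilon_\Omega V$. So (5.2) follows from Proposition 4.1.

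Combining (3.5), Lemma 3.2 and (5.2), we obtain
$$\varepsilon^{-1}a_0(w_\varepsilon,v)+\mathcal B_\varepsilon(u_0,v)\to0,\qquad|\mathcal B_\varepsilon(u_0,v)|\le C\mathcal D\|\nabla^mv\|_Y,\tag{5.3}$$
for all $v\in\mathcal H$ with $\nabla^mv\in Y$.

Take $v=v_F$. By Lemma 2.2, $u^1_\varepsilon$ is well defined and satisfies the stated bound. The family $\varepsilon^{-1}w_\varepsilon-u^1_\varepsilon$ is bounded in $H^{m-1/2}(\Omega)$ and tends to $0$ in the sense of distributions. By Rellich's theorem it tends to $0$ in $H^s(\Omega)$ for $s<m-\frac12$. ∎

**Proof of Corollary 3.** Let $(\cdot,\cdot)$ be the inner product of $L^2(\Omega)$, or of $L^2(\partial\Omega)$ in the Steklov case. Let $K_\varepsilon$ be the compact self-adjoint solution operator on that space. In the Neumann and Steklov cases, it acts on the orthogonal complement of the constants.

Let $u_\varepsilon,u_0$ have datum $f$, and let $v$ be the homogenized solution with datum $f'$. Then
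$$((K_\varepsilon-K_0)f,f')=a_0(w_\varepsilon,v)+\varepsilon^m(\chi^\varepsilon\Phi,f').$$
By (3.9) and Lemma 2.2, $\|K_\varepsilon-K_0\|\le C\varepsilon$.

The last term vanishes in the Steklov case. In the other cases it is $O(\varepsilon^{m+1})$ when $f'\in H^1(\Omega)$. Indeed, move $S_\varepsilon$ to the other factor. By (1.2) and Poincaré's inequality,
$$\|S_\varepsilon((\chi^\varepsilon)^Tf')\|_{L^2(\{\delta>2\ell\})}\le C\varepsilon\|\nabla f'\|_{L^2(\Omega)}.$$
Thus (5.3) gives
$$((K_\varepsilon-K_0)\phi_i,\phi_j)=-\varepsilon\lambda^{-2}\mathcal B_\varepsilon(\phi_i,\phi_j)+o(\varepsilon).$$
By first-order perturbation theory, the eigenvalues of $K_\varepsilon$ near $1/\lambda$ equal $1/\lambda$ plus the eigenvalues of the symmetric matrix on the left, up to $O(\varepsilon^2)$. Taking reciprocals proves the corollary. ∎

**Proof of Theorem 4.** We are in case (D) with $m=1$. For $\phi\in C^1(\mathbb T^d;\mathbb R^n)$, let $\gamma[\phi]$ be associated with the layer profile
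$$r_D=1_D\,A\nabla\big((1-\rho_D)\phi\big).$$
By coercivity of $\bar A$, there is a unique vector $\bar\phi=\mathcal M(\nu,\theta)[\phi]\in\mathbb R^n$ such that
$$\bar A(\bar\phi\otimes\nu)\cdot(e\otimes\nu)=\gamma[\phi](\nu,\theta)\cdot(e\otimes\nu)\qquad\text{for all }e\in\mathbb R^n.\tag{5.4}$$
The stated properties of $\mathcal M$ follow from Proposition 4.1.

Put $G_\varepsilon(x)=(1-\rho_{\Omega/\varepsilon}(x/\varepsilon))\,g(x,x/\varepsilon)$, and let $\|g\|$ be the $C^1$ norm of $g$ on $\overline\Omega\times\mathbb T^d$. The function $G_\varepsilon$ is supported in $\{\delta\le3\ell\}$, and
$$\varepsilon^{-1/2}\|G_\varepsilon\|_{L^2(\Omega)}+\varepsilon^{1/2}\|\nabla G_\varepsilon\|_{L^2(\Omega)}\le C\|g\|.$$
By interpolation, $\|G_\varepsilon\|_{H^{1/2}(\Omega)}\le C\|g\|$. Since $u_\varepsilon^{\rm bl}-G_\varepsilon\in H^1_0(\Omega)$, (3.4) gives
$$\int_\Omega F\cdot(u_\varepsilon^{\rm bl}-G_\varepsilon)=-\int_\Omega A^\varepsilon\nabla G_\varepsilon\cdot\mathcal P^\varepsilon_\Omega\nabla v_F .\tag{5.5}$$
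By Lemmas 3.1(a) and 2.2, $\|u_\varepsilon^{\rm bl}\|_{H^{1/2}(\Omega)}\le C\|g\|$. By (1.3) and Lemma 2.2, the same bound holds for $\bar u_\varepsilon$.

It therefore suffices to prove convergence in the sense of distributions. By density and linearity, we may also assume $g(x,y)=a(x)\phi(y)$, with $a$ scalar and both factors smooth. Then $A^\varepsilon\nabla G_\varepsilon$ differs from $\varepsilon^{-1}a(x)\,r_{\Omega/\varepsilon}(x/\varepsilon)$ by a uniformly bounded function supported in the layer. By (5.5) and Proposition 4.1,
$$\int_\Omega F\cdot u_\varepsilon^{\rm bl}=-\int_{\partial\Omega}a\,\gamma[\phi]\Big(\nu(x),\frac x\varepsilon\Big)\cdot\nabla v_F\,d\sigma+o(1).$$

By the proof of Lemma 2.2, $(\nabla v_F)^*\in L^2(\partial\Omega)$, and the trace of $\nabla v_F$ is its nontangential limit. Since $v_F=0$ on $\partial\Omega$, the tangential part of this limit vanishes, as one sees by restricting $v_F$ to vertical translates of a boundary graph. Thus $\nabla v_F=e(x)\otimes\nu(x)$ a.e. on $\partial\Omega$. By (5.4) and (1.3), the right side above equals $\int_\Omega F\cdot\bar u_\varepsilon+o(1)$. ∎

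## 6. Failure without symmetry

Verchota and Vogel [VV] showed that $L^2$ solvability can fail for nonsymmetric systems in planar Lipschitz domains. We use an explicit corner singularity, and convert it into a lower bound for the homogenization error by subharmonicity.

**Proof of Theorem 5.** We regard a complex scalar equation as a real $2\times2$ system. Coercivity then means $\operatorname{Re}(A\xi\cdot\bar\xi)\ge\mu|\xi|^2$. In this section the dot product is complex bilinear.

**The singular solution.** For $k>1$ let
$$A_0=\begin{pmatrix}1&-\frac i2(k-k^{-1})\\-\frac i2(k-k^{-1})&1\end{pmatrix},\qquad\lambda=\frac{2\pi i}{2\ln k+i\pi}.$$
Then $\operatorname{Re}(A_0\xi\cdot\bar\xi)=|\xi|^2$ and $\operatorname{Re}\lambda=2\pi^2/(\pi^2+4\ln^2k)$. Fix $k$ so large that
$$0<2\operatorname{Re}\lambda<\min\{s,1\}.$$

In the first quadrant, with principal branches, put
$$h(x)=(x_1+ikx_2)^\lambda-(x_1-ix_2/k)^\lambda .$$
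Both terms solve $\operatorname{div}(A_0\nabla h)=0$, because $ik$ and $-i/k$ are the roots of $1+z^2-i(k-k^{-1})z$. Clearly $h=0$ on $\{x_2=0\}$. Also $h=0$ on $\{x_1=0\}$, because $\lambda(2\ln k+i\pi)=2\pi i$.

Let $\zeta$ be smooth, equal to $1$ on $[0,\frac14]$ and to $0$ on $[\frac12,\infty)$. Set
$$u_0=\zeta(x_1)\zeta(x_2)h,\qquad f=-\operatorname{div}(A_0\nabla u_0).$$
Since $\operatorname{Re}\lambda>0$, we have $u_0\in H_0^1(\Omega)$. Since $f$ vanishes near the origin, $f\in C^\infty(\overline\Omega)$.

**The periodic coefficients.** Let $e=(i/k,1)$. For complex $t$ with $|t|<\frac12$, put
$$A_t(y)=A_0+t\exp(2\pi iy_1)\,e\otimes e .$$
This is coercive with constant $1-2|t|$. Its homogenized matrix is holomorphic in $t$. It is unchanged when $t$ is rotated, since a rotation of $t$ only translates $A_t$. Hence it equals $A_0$ for all $t$.

Let $u_{\varepsilon,t}\in H^1_0(\Omega)$ solve $-\operatorname{div}(A_t^\varepsilon\nabla u_{\varepsilon,t})=f$. Its homogenized limit is $u_0$. Since $A_0^T=A_0$ as a complex matrix,
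$$I_\varepsilon(t):=\int_\Omega(u_{\varepsilon,t}-u_0)f=-t\int_\Omega\exp(2\pi ix_1/\varepsilon)\,(e\cdot\nabla u_{\varepsilon,t})(e\cdot\nabla u_0).$$
The function $I_\varepsilon$ is holomorphic and vanishes at $0$. It is bounded on $|t|\le\frac14$, uniformly in $\varepsilon$. Moreover,
$$I_\varepsilon'(0)=-\int_0^1\exp(2\pi ix_1/\varepsilon)\,G(x_1)\,dx_1,\qquad G(x_1)=\int_0^1(e\cdot\nabla u_0)^2\,dx_2.$$

We have $e\cdot\nabla h=i(k+k^{-1})\lambda\,(x_1+ikx_2)^{\lambda-1}$, and
$$\int_0^{1/4}(x_1+ikx_2)^{2\lambda-2}\,dx_2=\frac{(x_1+ik/4)^{2\lambda-1}-x_1^{2\lambda-1}}{ik(2\lambda-1)}.$$
So $G(x_1)$ is a nonzero multiple of $\zeta(x_1)x_1^{2\lambda-1}$, plus a function in $C^\infty[0,1]$. The standard endpoint asymptotics of Fourier integrals give
$$I'_\varepsilon(0)=C_0\,\varepsilon^{2\lambda}+O(\varepsilon),\qquad C_0\ne0.\tag{6.1}$$

**Choice of $t$.** The function $\ln|I_\varepsilon(t)/t|$ is subharmonic, so
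$$\ln|I'_\varepsilon(0)|\le\ln4+\operatorname*{avg}_{|t|=1/4}\ln|I_\varepsilon(t)|.$$
Take $\varepsilon=1/j$ and divide by $\ln j$. The integrands are uniformly bounded above. The reverse Fatou lemma and (6.1) give
$$-2\operatorname{Re}\lambda\le\operatorname*{avg}_{|t|=1/4}\ \limsup_{j\to\infty}\frac{\ln|I_{1/j}(t)|}{\ln j}.$$
Hence, for some $t$ with $|t|=\frac14$, this upper limit is strictly greater than $-s$. Since $|I_\varepsilon(t)|\le\|f\|_{L^2}\|u_{\varepsilon,t}-u_0\|_{L^2}$, the real form of $A_t$ has the required property. ∎
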